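\documentclass[10pt]{article}
\usepackage{mathptmx,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\DeclareMathOperator{\D}{D}
\DeclareMathOperator{\DM}{F}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\lcm}{lcm}
\newcommand{\nid}{\noindent}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\newcommand{\ncl}[1]{\overline{\left\langle #1\right\rangle}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\vp}{\varphi}

\begin{document}

\title{\textbf{Divisibility growth and nilpotency\\ in finitely generated groups}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\nid We determine the finitely generated groups whose divisibility function grows slowly. Every non-trivial element of length $n$ lies outside a subgroup of index $O(\log n)$ exactly when the group is virtually abelian, and outside a subgroup of polylogarithmic index exactly when it is virtually nilpotent. This settles, for all finitely generated groups, the question that Bogopolski asked for free groups. Our main result is a gap theorem: in every group that is not virtually nilpotent, the index required exceeds $\exp((\log n)^{1/4-o(1)})$ for infinitely many $n$. We assume neither linearity nor the existence of a free subgroup.
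\end{abstract}

\nid 2020 MSC classes: 20E26, 20F69, 20B15

\nid keywords: \emph{divisibility functions, laws, nilpotent groups, permutation groups, residual finiteness.}

\section{Introduction}

\nid This article asks how easily the elements of a group can be omitted from subgroups of small index. Let $\Gamma$ be a group with a finite generating set $X$ and word length $\norm{\cdot}_X$. The \emph{divisibility function} assigns to $\gamma\ne1$ the number
\[ \D_\Gamma(\gamma)=\min\{[\Gamma:\Delta]~:~\gamma\notin\Delta\}, \]
which is $\infty$ if $\gamma$ lies in every subgroup of finite index. Its maximum over the non-trivial elements of length at most $n$ is written $\max\D_{\Gamma,X}(n)$. Allowing only normal subgroups $\Delta$ gives a function $\DM_{\Gamma,X}(n)\geq\max\D_{\Gamma,X}(n)$, introduced by Bou-Rabee \cite{Bou}.\smallskip

\nid For $\Z$ both functions grow like $\log n$. Bogopolski \cite[Problem 15.35]{Kou} asked whether $\max\D$ is also logarithmic for free groups. Bou-Rabee and McReynolds \cite{BM} proved that this fails for every group with a nonabelian free subgroup. They also proved that a finitely generated linear group is virtually nilpotent if and only if $\DM_{\Gamma,X}$ is at most polylogarithmic. These two theorems point to a common question.\smallskip

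\nid\textbf{Question 1.} \emph{For which finitely generated groups is $\max\D_{\Gamma,X}(n)$ logarithmic, and for which is it polylogarithmic?}\smallskip

\nid Our first result is a complete answer. The relation $\preceq$ is recalled in Section \ref{Prelim}.

\begin{thm}\label{Classification}
Let $\Gamma$ be a finitely generated group.
\begin{itemize}
\item[(a)] $\max\D_{\Gamma,X}(n)\preceq\log n$ if and only if $\Gamma$ is virtually abelian.
\item[(b)] $\max\D_{\Gamma,X}(n)\preceq(\log n)^r$ for some $r$ if and only if $\Gamma$ is virtually nilpotent. The same holds with $\DM_{\Gamma,X}$ in place of $\max\D_{\Gamma,X}$.
\end{itemize}
\end{thm}

\nid\textbf{Question 2.} \emph{How fast must $\max\D_{\Gamma,X}(n)$ grow when $\Gamma$ is not virtually nilpotent?}\smallskip

\nid The following gap theorem is the main result of the article, and Theorem \ref{Classification} is deduced from it.

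\begin{thm}\label{Gap}
There is an absolute constant $c>0$ such that, for every finitely generated group $\Gamma$ that is not virtually nilpotent,
\[ \max\D_{\Gamma,X}(n)\geq\exp\left(c\left(\frac{\log n}{\log\log n}\right)^{1/4}\right) \]
for infinitely many $n$.
\end{thm}

\nid For groups with a nonabelian free subgroup, this bound is due to Kozma and Thom \cite{KT}, who constructed short laws for symmetric groups. To our knowledge it is still the best published lower bound for free groups. The best published upper bounds there are linear; see Buskin \cite{Bus} and Beker--Mili\'cevi\'c--Mrazovi\'c \cite{BMM}. Theorem \ref{Gap} says that the Kozma--Thom bound is forced by the mere failure of virtual nilpotency.\smallskip

\nid The earlier methods do not reach this generality. The counting inequality of \cite{BM} compares the size of a ball with the number of normal subgroups of small index. Without normality, there can be $m!$ subgroups of index $m$, and the comparison gives nothing beyond a logarithm. One can also evaluate a law of $S_m$ on short elements of $\Gamma$ (see Bradford \cite{Bra} for this approach). However, the value may be trivial, for instance when $\Gamma$ satisfies a law itself.\smallskip

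\nid We instead look for degrees at which the finite actions of $\Gamma$ set a record. The record may be a new alternating section, a new element order, or a new derived length. The action that sets it serves as a witness: we build a short element that survives there and dies in every action of smaller degree. For the first kind of record we need laws that spare a given simple group. Recall that $G$ \emph{involves} $T$ if $T$ is a quotient of a subgroup of $G$.

\begin{thm}\label{RelativeLaw}
There is an absolute constant $C$ with the following property. Let $m\geq4$ and let $T$ be a nonabelian finite simple group of order at most $(m+1)!$. Then there is a word of length at most $\exp(C(\log m)^4\log\log m)$ that is not a law of $T$, but is a law of every subgroup of $S_m$ that does not involve $T$.
\end{thm}

\nid When there are no nonabelian composition factors, the gap is polynomial.

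\begin{thm}\label{SolvableGap}
Let $\Gamma$ be finitely generated and not virtually nilpotent, and suppose that all of its finite quotients are solvable. Then there is $\epsilon>0$ such that $\max\D_{\Gamma,X}(n)\geq n^\epsilon$ for infinitely many $n$. If $\Gamma$ is not solvable, one can take $\epsilon=1/5$.
\end{thm}

\nid We do not obtain a polynomial gap for all groups. The exponent $1/4$ in Theorem \ref{Gap} is inherited from the diameter bound of Helfgott and Seress \cite{HS}. On the other side, the lamplighter group shows that no gap can extend beyond $\sqrt{n\log n}$; see Section \ref{Solvable}.\smallskip

\nid Several ingredients come from earlier work. Least common multiples and their construction by nested commutators are from \cite{BM}. Combining powers of random words with an induction on blocks is the method of \cite{KT}, developed further in \cite{BT}. What we add is control of the value in a witness, and the choice of witnesses. A reduction to the residually solvable case through nonabelian chief factors also appears in the work of Eberhard, Maini, Sabatini and Tracey \cite{EMST} on word growth.

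\section{Divisibility functions and permutation groups}\label{Prelim}

\paragraph{Notation.} We write $f\preceq g$ if $f(n)\leq Cg(Cn)$ for some $C$ and all $n$. The normal closure of $\gamma$ is $\ncl{\gamma}$, and $G^{(i)}$ is the $i$th derived subgroup of $G$. The letter $C$ denotes absolute constants, which may change from line to line. For $r\geq4$ put
\[ \Phi(r)=(\log r)^4\log\log r. \]

\paragraph{1. A reformulation.} Let $\Omega_m(\Gamma)$ be the intersection of the subgroups of index at most $m$ in $\Gamma$. Let $\cQ(m)$ be the collection of permutation groups induced by the transitive actions of $\Gamma$ of degree at most $m$. An element lies in $\Omega_m(\Gamma)$ exactly when it is trivial in every member of $\cQ(m)$. Every finite quotient of $\Gamma$ belongs to some $\cQ(m)$.

Let $\lambda(m)$ be the least length of a non-trivial element of $\Omega_m(\Gamma)$. Directly from the definitions,
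\begin{equation}\label{Inverse}
\max\D_{\Gamma,X}(n)>m\quad\Longleftrightarrow\quad\lambda(m)\leq n.
\end{equation}
If $\Delta\leq\Gamma$, then $\Omega_m(\Delta)\leq\Omega_m(\Gamma)$. Hence, if $\Delta$ has a finite generating set $Y$, there is a constant $K$ with
\begin{equation}\label{Subgroup}
\max\D_{\Delta,Y}(n)\leq\max\D_{\Gamma,X}(Kn)\quad\text{for all }n.
\end{equation}

\paragraph{2. Quoted results.} We use the following theorems, several of which depend on the classification of finite simple groups. Let $\diam(r)$ be the largest diameter of a connected Cayley graph of a transitive permutation group of degree at most $r$.

\begin{itemize}
\item[(A)] (Helfgott--Seress \cite{HS}, using Babai--Seress \cite{BS}.) For $r\geq4$, $\log\diam(r)\leq C\Phi(r)$.
\item[(B)] (Mar\'oti \cite{Mar}.) Let $H$ be primitive of degree $r$. Then $|H|<r^{1+\log_2r}$, or $H$ is one of four Mathieu groups, or $(A_a)^b\leq H\leq S_a\wr S_b$ in the product action on $b$-tuples of subsets of a fixed size. In the last case $a\geq2$ and $a^b\leq r$.
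\item[(C)] (Dixon \cite{Dix}; P\'alfy \cite{Pal}, Wolf \cite{Wolf}.) A solvable permutation group of degree $r$ has derived length at most $\frac52\log_3r$. If it is primitive, its order is at most $r^{13/4}$.
\item[(D)] (Liebeck--Shalev \cite{LS}.) If $T$ is a nonabelian finite simple group and $1\ne t\in T$, then every element of $T$ is a product of at most $C\log|T|$ conjugates of $t$.
\item[(E)] (Zelmanov \cite{Zel}.) The order of a finite group is bounded in terms of its exponent and its number of generators.
\item[(F)] (Rosenblatt \cite{Ros}.) A finitely generated solvable group that is not virtually nilpotent contains a free subsemigroup on two generators.
\item[(G)] (Diaconis--Saloff-Coste \cite{DSC}.) Let a finite group $G$ have diameter at most $\delta$ with respect to a generating $q$-tuple. The \emph{lazy walk} stays put with probability $1/2$, and otherwise multiplies by a uniformly chosen generator or inverse generator. Its spectral gap is at least $1/(4q\delta^2)$. Consequently, after $\ell\geq4q\delta^2\log(2|G|)$ steps, each element has probability between $1/(2|G|)$ and $3/(2|G|)$.
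\end{itemize}

\paragraph{3. Orders of elements.} We need two consequences of (B).

\begin{lemma}\label{OddOrder}
Let $r\geq4$ and let $H$ be primitive of degree at most $r$. There is an odd integer $j\leq r$ such that a proportion at least $\exp(-C(\log r)^2)$ of the elements $h\in H$ satisfy $h^j=1$.
\end{lemma}

\begin{proof}
In the last case of (B) we have $b\leq\log_2r$. So $|H|\leq\exp(C(\log r)^2)$ unless we are in that case with $a\geq5$, and under this bound $j=1$ works. Otherwise let $j$ be the odd member of $\{a-1,a\}$. The $j$-cycles make up a proportion at least $1/a$ of $A_a$, and $(A_a)^b$ has index at most $2^bb!$ in $H$. The required proportion is therefore at least $1/(a^b2^bb!)\geq1/(r^2b!)$.
\end{proof}

\begin{lemma}\label{Exponent}
Let $Q$ be transitive of degree $m$. If $Q$ does not involve $A_k$, where $k\geq5$, then its exponent is at most $\exp(C_k(\log m)^2)$, with $C_k$ depending only on $k$. If $Q$ is solvable, its exponent is at most $m^{13/4}$.
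\end{lemma}

\begin{proof}
We induct on $m$, the case $m=1$ being trivial. Choose a system of $r\geq2$ blocks, possibly singletons, on which $Q$ induces a primitive group $H$. The stabilizer of a block induces on that block a transitive group $Q_1$ of degree $m/r$. Both $H$ and $Q_1$ are involved in $Q$, and the exponent of $Q$ is at most $|H|$ times the exponent of $Q_1$.

If $A_k$ is not involved in $Q$, then $a<k$ in the last case of (B). Hence $|H|\leq\exp(C_k(\log r)^2)$ in all cases. Since $(\log r)^2+(\log(m/r))^2\leq(\log m)^2$, the first assertion follows. The second follows in the same way from (C).
\end{proof}

\section{Least common multiples with a witness}

\nid Call a non-trivial finite group \emph{prime} if no two of its non-trivial normal subgroups, equal or not, commute elementwise. Nonabelian finite simple groups are prime. The following is the construction of \cite[Proposition 4.1]{BM}, with non-triviality now certified in a prime quotient.

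\begin{lemma}\label{LCM}
Let $\pi\colon G\to M$ be a homomorphism from a finitely generated group to a prime group. Suppose that every element of $M$ is the image of an element of length at most $\delta$. Let $g_1,\dots,g_N\in G$ have length at most $\ell$ and non-trivial images.
\begin{itemize}
\item[(a)] There is $g\in\bigcap_i\ncl{g_i}$ with $\pi(g)\ne1$ and $\norm{g}\leq4N^2(\ell+2\delta)$.
\item[(b)] For each $d\geq0$ there is $g\in\ncl{g_1}^{(d)}$ with $\pi(g)\ne1$ and $\norm{g}\leq4^d(\ell+2\delta)$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $g$ and $h$ have non-trivial images. The normal closure of $\pi(h)$ has trivial centralizer, since that centralizer is normal and $M$ is prime. Hence $\pi([g,chc^{-1}])\ne1$ for some $c$ of length at most $\delta$. This commutator lies in $\ncl{g}\cap\ncl{h}$. If $g$ and $h$ have length at most $\ell$, its length $\ell'$ satisfies $\ell'+2\delta\leq4(\ell+2\delta)$.

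Starting with a list of $2^d$ elements, pair them off, replace each pair by such a commutator, and repeat. After $d$ rounds one element remains. It has non-trivial image and length at most $4^d(\ell+2\delta)$. For (a), pad the given list by repetitions until it has $2^d<2N$ terms. For (b), use $2^d$ copies of $g_1$.
\end{proof}

\nid Prime quotients see all of a finite group except a solvable part.

\begin{lemma}\label{Radical}
In a finite group $Q$, the intersection $R$ of the kernels of all surjections onto prime groups is solvable.
\end{lemma}

\begin{proof}
Let $N$ be a nonabelian chief factor of $Q$. In $Q/C_Q(N)$, the inner automorphisms of $N$ form a minimal normal subgroup with trivial centralizer. Every non-trivial normal subgroup contains this one, so $Q/C_Q(N)$ is prime. Thus $R$ centralizes $N$. In a chief series of $Q$ passing through $R$, every factor below $R$ must therefore be abelian.
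\end{proof}

\section{Laws that spare a simple group}

\nid In this section we prove Theorem \ref{RelativeLaw}. Fix $m$ and $T$ as in its statement, and note that $\log_2|T|\leq m^2$.

\paragraph{1. Generators for $T$.} We first choose generators that reach every element quickly, by the argument of Babai and Szemer\'edi \cite{BSz}. Set $K_0=\{1\}$. As long as $K_i^{-1}K_i\ne T$, pick $t_{i+1}$ outside this set and put $K_{i+1}=K_i\cup K_it_{i+1}$. Each step doubles $|K_i|$, so the process stops after $q\leq m^2$ steps. Every element of $T$ is then a product of at most $2q$ of the elements $t_i^{\pm1}$.

Let $F$ be free on $y_1,\dots,y_q$ and define $\pi\colon F\to T$ by $\pi(y_i)=t_i$. By Schreier's lemma, $\ker\pi$ is generated by words of length at most $4q+1$. Call an action of $F$ on a finite set \emph{admissible} if the induced permutation group does not involve $T$. Admissibility is preserved by restricting to an orbit, by passing to a system of blocks, and by precomposing with an endomorphism of $F$.

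\paragraph{2. Primitive actions.} The first step is to kill the admissible primitive actions.

\begin{prop}\label{Primitive}
Let $4\leq r\leq2m$. There is an endomorphism $\sigma$ of $F$ such that $\pi\circ\sigma=\pi$, the subgroup $\sigma(F)$ acts trivially in every admissible primitive action of degree at most $r$, and
\[ \log\max_i\norm{\sigma(y_i)}\leq C(\log m+\Phi(r)). \]
\end{prop}

\begin{proof}
Let $\vp\colon F\to H$ be the surjection given by an admissible primitive action of degree at most $r$. The group $H/\vp(\ker\pi)$ is a quotient of both $H$ and $T$. As $T$ is simple and is not involved in $H$, this quotient is trivial. So $H$ is generated by the images of the words of length at most $4q+1$ in $\ker\pi$.

It follows that $(\vp,\pi)$ maps $F$ onto $H\times T$. By first reaching the second coordinate and then correcting the first, we see that $H\times T$ has diameter at most
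\[ \delta=2q+(4q+1)\diam(r) \]
with respect to the images of the $y_i$. Put $\ell=\lceil4q\delta^2\log(2\,r!\,|T|)\rceil$. This number does not depend on $\vp$, and (A) gives $\log\ell\leq C(\log m+\Phi(r))$.

Fix an involution $\tau\in T$, which exists by the Feit--Thompson theorem. Let $u\in F$ be the position of the lazy walk after $\ell$ steps, conditioned on $\pi(u)=\tau$. Applying (G) to $H\times T$ and to $T$ shows that $\vp(u)$ takes each value in $H$ with probability at least $1/(3|H|)$. By Lemma \ref{OddOrder}, with probability at least
\[ \theta=\tfrac13\exp(-C(\log r)^2) \]
we have $\vp(u^j)=1$ for some odd $j\leq r$. On the other hand, $\pi(u^j)=\tau$ for every odd $j$.

There are at most $r\,(r!)^q$ actions to consider. Take
\[ N=\left\lceil\theta^{-1}\log\left(2r\,(r!)^q\right)\right\rceil \]
independent samples $u_1,\dots,u_N$. By the union bound, with probability at least $1/2$ each admissible primitive action of degree at most $r$ kills one of the words
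\[ u_a^j\qquad(1\leq a\leq N,\ \ 1\leq j\leq r,\ \ j\text{ odd}). \]
Fix such samples and apply Lemma \ref{LCM}(a) to this list, with witness $\pi$. We obtain $z\in F$ that is killed by all of these actions and satisfies
\[ \pi(z)\ne1,\qquad\norm{z}\leq4(Nr)^2(r\ell+4q). \]

By (D), each $t_i$ is a product of at most $C\log|T|$ conjugates of $\pi(z)$. Lift the conjugating elements to words of length at most $2q$, and let $\sigma(y_i)$ be the corresponding product of conjugates of $z$. Then $\pi\circ\sigma=\pi$ and $\sigma(F)\leq\ncl{z}$. The length bound follows from the bounds on $q$, $\ell$ and $N$.
\end{proof}

\paragraph{3. Proof of Theorem \ref{RelativeLaw}.} Because the endomorphisms above do not change values in $T$, they can be composed freely.

\begin{proof}
For $1\leq i\leq\log_2m$, let $\sigma_i$ be given by Proposition \ref{Primitive} with $r=2^{i+1}$. For $0\leq s\leq\log_2m$ we construct a word $w_s$ with $\pi(w_s)\ne1$ that acts trivially in every admissible action whose orbits have size less than $2^{s+1}$.

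Take $w_0=y_1$. For $s\geq1$, the words
\[ \sigma_1(w_{s-1}),\ \sigma_2(w_{s-2}),\ \dots,\ \sigma_s(w_0) \]
have non-trivial images under $\pi$. Let $w_s$ be obtained from them by Lemma \ref{LCM}(a).

To check the required property, it is enough to consider an admissible transitive action $\vp$ of degree $n$ with $2\leq n<2^{s+1}$. Choose a system of $r\geq2$ blocks on which the action is primitive, and let $2^i\leq r<2^{i+1}$. Then $1\leq i\leq s$, and $\sigma_i(F)$ stabilizes every block. The admissible action $\vp\circ\sigma_i$ therefore has orbits of size at most $n/r<2^{s-i+1}$. By induction it kills $w_{s-i}$. So $\vp$ kills $\sigma_i(w_{s-i})$, and hence it kills $w_s$.

Since $\Phi(2^{i+1})\leq Ci^4\log(i+1)$, there is an absolute constant $C_0$ with
\[ \log\norm{w_s}\leq\max_{1\leq i\leq s}\Big(\log\norm{w_{s-i}}+C_0\big(\log m+i^4\log(i+1)\big)\Big). \]
Using $(s-i)^4+i^4\leq s^4$, we obtain by induction
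\[ \log\norm{w_s}\leq C_0\big(s\log m+s^4\log(s+1)\big). \]
For $s=\lfloor\log_2m\rfloor$ the right side is at most $C\Phi(m)$. The word $w_s$ is not a law of $T$, because $\pi(w_s)\ne1$. It is a law of every $H\leq S_m$ that does not involve $T$, because each homomorphism $F\to H$ is an admissible action of degree $m<2^{s+1}$.
\end{proof}

\section{Groups with solvable finite quotients}\label{Solvable}

\paragraph{1. Two lemmas.} The first lemma finds short elements deep in the derived series.

\begin{lemma}\label{Derived}
Let $P$ be a finite quotient of $\Gamma$ with $P^{(d)}\ne1$. Then some element of $\Gamma^{(d)}$ of length at most $4^d(1+3\log_2|P|)$ has non-trivial image in $P$.
\end{lemma}

\begin{proof}
Put $c=\lfloor\log_2|P|\rfloor$. Suppose that $P^{(i)}$ is normally generated by the image of a set $S\subset\Gamma^{(i)}$ of elements of length at most $\ell_i$. For $i=0$ this holds with $\ell_0=1$.

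Let $N_t\leq P$ be generated by the images of the conjugates of $S$ by elements of length at most $t$. If $N_t=N_{t+1}$, then $N_t$ is normal and so equals $P^{(i)}$. Each strict inclusion at least doubles the order, so $N_c=P^{(i)}$. The commutators of pairs of these generators normally generate $P^{(i+1)}$. They come from elements of $\Gamma^{(i+1)}$ of length at most $\ell_{i+1}=4(\ell_i+2c)$.

Since $\ell_{i+1}+3c\leq4(\ell_i+3c)$, we get $\ell_d\leq4^d(1+3c)$. One of the normal generators of $P^{(d)}$ is non-trivial.
\end{proof}

\nid The second lemma descends one abelian layer using positive words only.

\begin{lemma}\label{Positive}
For each integer $J\geq1$ there are distinct positive words $U,V$ in two letters, both of length $8J^3$, with the following property. If $x$ has order at most $J$ and $yx^{-1}$ lies in an abelian normal subgroup, then $U(x,y)=V(x,y)$.
\end{lemma}

\begin{proof}
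Put $l=8J^3$ and $a=yx^{-1}$. A positive word $z_0\cdots z_{l-1}$ in $x$ and $y$ has the value
\[ \Big(\prod_{i\,:\,z_i=y}x^iax^{-i}\Big)x^l. \]
The conjugates of $a$ commute. So if $x$ has order $j$, this value depends only on the number of occurrences of $y$ in each residue class of positions modulo $j$. Taken over all $j\leq J$, these counts have at most $(l+1)^{J^2}<2^l$ possible values. Two distinct words therefore have the same counts.
\end{proof}

\paragraph{2. Proof of Theorem \ref{SolvableGap}.}

\begin{proof}
We may assume that $\Gamma$ is residually finite, since otherwise $\max\D_{\Gamma,X}(n)$ is eventually infinite. Let $d(m)$ be the largest derived length of a member of $\cQ(m)$.

Suppose first that $\Gamma$ is not solvable. Then $d(m)$ is unbounded, so $d(m+1)>d(m)$ for infinitely many $m$. For such an $m$, put $d=d(m)$ and choose $P\in\cQ(m+1)$ with $P^{(d)}\ne1$. The element supplied by Lemma \ref{Derived} is non-trivial, and it lies in $\Gamma^{(d)}\leq\Omega_m(\Gamma)$. By (C), $4^d\leq m^{3.2}$. Hence, when $m$ is large,
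\[ \lambda(m)\leq m^{3.2}\big(1+3\log_2(m+1)!\big)\leq m^5. \]
By (\ref{Inverse}), we can take $\epsilon=1/5$.

Now suppose that $\Gamma$ is solvable, of derived length $d$. By (F), there are $x_0,y_0\in\Gamma$ that generate a free semigroup. Given $m$, let $U,V$ be the words of Lemma \ref{Positive} for $J=\lceil m^{13/4}\rceil$, and define
\[ x_{i+1}=U(x_i,y_i),\qquad y_{i+1}=V(x_i,y_i). \]
By induction, $x_i$ and $y_i$ are distinct positive words in $x_0,y_0$, both of length $(8J^3)^i$. In particular, $x_d\ne y_d$ in $\Gamma$.

Let $Q\in\cQ(m)$. By Lemma \ref{Exponent}, its elements have order at most $J$. If $x_i$ and $y_i$ agree in $Q/Q^{(i)}$, then Lemma \ref{Positive}, applied in $Q/Q^{(i+1)}$, shows that $x_{i+1}$ and $y_{i+1}$ agree there. As $Q^{(d)}=1$, the elements $x_d$ and $y_d$ agree in $Q$. Thus $x_dy_d^{-1}$ is a non-trivial element of $\Omega_m(\Gamma)$, and
\[ \lambda(m)\leq2(8J^3)^d\max\{\norm{x_0}_X,\norm{y_0}_X\}. \]
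This is polynomial in $m$, and (\ref{Inverse}) completes the proof.
\end{proof}

\paragraph{3. A limit to the gap.} The lamplighter group $\Gamma=(\Z/2)\wr\Z$ satisfies $\max\D_{\Gamma,X}(n)\preceq\sqrt{n\log n}$, by the argument Robson \cite{Rob} used for separating words. Take a non-trivial element of length at most $n$ in the standard generators. If its image in $\Z$ is non-zero, a subgroup of index $O(\log n)$ omits it. Otherwise it is a non-zero Laurent polynomial $f$ over $\mathbf{F}_2$ with exponents in $[-n,n]$.

The polynomials $(t^p-1)/(t-1)$, for odd primes $p$, are pairwise coprime. Comparing degrees and using the Prime Number Theorem, we find $p=O(\sqrt{n\log n})$ such that $t^p-1$ does not divide $f$. The element then survives in $(\Z/2)\wr(\Z/p)$, which is a transitive group of degree $2p$.

\section{The proofs of Theorems \ref{Gap} and \ref{Classification}}

\nid The proof of the gap theorem looks for records of two kinds: new alternating sections, and new element orders in prime quotients. If neither kind occurs infinitely often, Theorem \ref{SolvableGap} applies to a subgroup of finite index.

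\begin{proof}[Proof of Theorem \ref{Gap}]
It suffices to show that, for an absolute constant $C$,
\begin{equation}\label{Goal}
\log\lambda(m)\leq C\Phi(m)\quad\text{for infinitely many }m.
\end{equation}
Indeed, for $n=\lceil\exp(C\Phi(m))\rceil$ we then have $\max\D_{\Gamma,X}(n)>m$ by (\ref{Inverse}). Moreover, $\log m\geq c(\log n/\log\log n)^{1/4}$ for an absolute $c>0$ when $m$ is large.\smallskip

\nid\textbf{Case 1.} \emph{Every alternating group is involved in a finite quotient of $\Gamma$.}\smallskip

\nid For $k\geq5$, let $m$ be least such that some $P\in\cQ(m+1)$ involves $A_k$. Then $|A_k|\leq(m+1)!$, so $m\geq4$ and $m\to\infty$ as $k\to\infty$. Let $w$ be the word given by Theorem \ref{RelativeLaw} for $m$ and $T=A_k$.

Since $w$ is not a law of $A_k$, it is not a law of $P$. Choose a tuple in $P$ on which $w$ is non-trivial, and lift its entries to elements of $\Gamma$ of length at most $\diam(m+1)$. The value $\gamma$ of $w$ on these lifts is non-trivial. No member of $\cQ(m)$ involves $A_k$, so $w$ is a law of each of them, and $\gamma\in\Omega_m(\Gamma)$. Thus $\lambda(m)\leq\norm{w}\diam(m+1)$, and (\ref{Goal}) follows from (A).\smallskip

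\nid From now on, assume that some $A_k$ with $k\geq5$ is involved in no finite quotient of $\Gamma$. Let $o(m)$ be the largest order of an element in a prime quotient of a member of $\cQ(m)$, with $o(m)=1$ if there is no such quotient. By Lemma \ref{Exponent},
\begin{equation}\label{OrderBound}
\log o(m)\leq C_k(\log m)^2.
\end{equation}

\nid\textbf{Case 2.} \emph{The function $o(m)$ is unbounded.}\smallskip

\nid There are infinitely many $m$ with $o(m+1)>o(m)$. For such an $m$, put $J=o(m)$ and $\delta=\diam(m+1)$. Some member of $\cQ(m+1)$ has a prime quotient $M$ containing an element of order greater than $J$. Every element of $M$ lifts to an element of $\Gamma$ of length at most $\delta$. Let $g$ be such a lift of the element of large order.

The elements $g,g^2,\dots,g^J$ are non-trivial in $M$. By Lemma \ref{LCM}(a), there is
\[ z\in\bigcap_{j\leq J}\ncl{g^j},\qquad\norm{z}_X\leq4J^2(J+2)\delta, \]
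that is non-trivial in $M$. Put $d=\lceil\frac52\log_3m\rceil$. By Lemma \ref{LCM}(b), there is
\[ \gamma\in\ncl{z}^{(d)},\qquad\norm{\gamma}_X\leq4^d(\norm{z}_X+2\delta), \]
that is non-trivial in $M$.

Let $Q\in\cQ(m)$. In each prime quotient of $Q$, the element $g$ has order at most $J$, so $z$ is trivial there. By Lemma \ref{Radical}, the image of $\ncl{z}$ in $Q$ is solvable. By (C), its derived length is at most $d$, and so $\gamma$ is trivial in $Q$. Hence $\gamma\in\Omega_m(\Gamma)$. Now (A) and (\ref{OrderBound}) give
\[ \log\lambda(m)\leq C\Phi(m)+3C_k(\log m)^2. \]
The second term is at most $\Phi(m)$ for large $m$, which proves (\ref{Goal}).\smallskip

\nid\textbf{Case 3.} \emph{The function $o(m)$ is bounded.}\smallskip

\nid The prime quotients of $\Gamma$ now have bounded exponent. By (E), they have bounded order. Since $\Gamma$ is finitely generated, the intersection $\Gamma_0$ of their kernels has finite index.

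By Lemma \ref{Radical}, the image of $\Gamma_0$ in every finite quotient of $\Gamma$ is solvable. Each finite index normal subgroup of $\Gamma_0$ contains a finite index normal subgroup of $\Gamma$, so every finite quotient of $\Gamma_0$ is solvable. Moreover, $\Gamma_0$ is finitely generated and not virtually nilpotent. Theorem \ref{SolvableGap}, together with (\ref{Subgroup}) and (\ref{Inverse}), bounds $\lambda(m)$ by a polynomial in $m$ for infinitely many $m$. This is stronger than (\ref{Goal}).
\end{proof}

\nid It remains to distinguish virtually abelian groups among the virtually nilpotent ones.

\begin{proof}[Proof of Theorem \ref{Classification}]
(b) If $\Gamma$ is virtually nilpotent, then $\DM_{\Gamma,X}(n)\preceq(\log n)^r$ for some $r$, by \cite[Theorem 0.2]{Bou} and \cite[Theorem 1.1]{BM}. If it is not, Theorem \ref{Gap} rules out every such bound for $\max\D_{\Gamma,X}$. Since $\max\D_{\Gamma,X}\leq\DM_{\Gamma,X}$, both equivalences follow.

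(b) being proved, we turn to (a). Suppose that $\Gamma$ has a free abelian subgroup $A$ of finite index. Elements outside $A$ are omitted by $A$. A non-trivial element of $A$ of length at most $n$ has a non-zero coordinate of size $O(n)$, and some prime $p=O(\log n)$ does not divide it. A subgroup of index $p$ in $A$ then omits the element. Hence $\max\D_{\Gamma,X}(n)\preceq\log n$.

Conversely, suppose that $\max\D_{\Gamma,X}(n)\preceq\log n$ and that $\Gamma$ is not virtually abelian. By (b), $\Gamma$ has a torsion-free nilpotent subgroup of finite index, and this subgroup is not abelian. In it, choose a non-central element $x$ of the second center and an element $y$ that does not commute with $x$. Then $z=[x,y]$ has infinite order and is central in $\Delta=\langle x,y\rangle$.

Let $Q$ be the group induced by a transitive action of $\Delta$ of degree at most $m$. Write $Z$ for its center, $S$ for a point stabilizer, and $t$ for the order of $z$ in $Q$. The element $x^ay^b$ is central in $Q$ exactly when $t$ divides both $a$ and $b$. So $Q/Z\cong(\Z/t)^2$, and the commutator induces the determinant pairing on this group.

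We have $S\cap Z=1$, because $S$ contains no non-trivial normal subgroup of $Q$. Hence $S$ is abelian and embeds in $Q/Z$ as an isotropic subgroup, which gives $|S|\leq t$. As $|Z|\geq t$,
\[ m\geq[Q:S]\geq t^2. \]
Therefore $z^e\in\Omega_m(\Delta)\leq\Omega_m(\Gamma)$ for $e=\lcm(1,\dots,\lfloor\sqrt m\rfloor)$. Chebyshev's estimate gives $\log e\leq C\sqrt m$, so $\lambda(m)\leq\norm{z}_X\exp(C\sqrt m)$ for every $m$. By (\ref{Inverse}), $(\log n)^2\preceq\max\D_{\Gamma,X}(n)$, a contradiction.
\end{proof}

\end{document}
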